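\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Q}{\mathbf Q}\newcommand{\Z}{\mathbf Z}\newcommand{\C}{\mathbf C}
\newcommand{\Qb}{\overline{\mathbf Q}}
\newcommand{\x}{\mathbf x}\newcommand{\z}{\mathbf z}
\newcommand{\eps}{\varepsilon}
\newcommand{\g}{\mathfrak g}\newcommand{\h}{\mathfrak h}\newcommand{\s}{\mathfrak s}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\tr}{tr}

\title{Convergents to non-quadratic algebraic numbers are Zariski dense}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\alpha$ be a real algebraic number of degree at least three. We prove that
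convergents to $\alpha$ of large and separated heights cannot satisfy a given
polynomial equation, and neither can the matrices of long disjoint blocks of its
partial quotients. The continuants of two disjoint blocks are almost coprime, and
no Newton-like iteration produces the convergents to $\alpha$. These results follow
from a general complement to the Subspace Theorem: a variety which spans the
ambient space, and in which the solutions at the critical exponent are dense, is
weighted homogeneous.
\end{abstract}

\maketitle

\section{Introduction and results}

Not a single real algebraic number of degree at least three is known to have
unbounded partial quotients. This problem is one instance of a broader expectation,
namely that the continued fraction expansion of such a number obeys no rule. Some
rules have been excluded with the help of the Subspace Theorem. Following work of
Adamczewski and Bugeaud \cite{AB05,AB07}, Bugeaud \cite{Bu13} showed, under a mild
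growth condition, that for large $N$ the first $N$ partial quotients cannot contain
two disjoint copies of a word of length $\eps N$, nor such a word and a disjoint
copy of its mirror image. It follows that the expansion has superlinear complexity
and is not automatic. Stephan \cite{St26} has recently given a quantitative bound
for the complexity. In another direction, Bugeaud and Nguyen \cite{BN23} proved that
only finitely many denominators of convergents belong to a given non-degenerate,
non-polynomial linear recurrence sequence of integers.

A repetition says that the matrices attached to two blocks of partial quotients are
equal, and a mirror image says that they are transposes of one another. In
\cite{Bu13} each of these two linear relations has its own linear forms and its own
analysis of the exceptional subspaces. Here we exclude all algebraic relations at
once.

Two irrational numbers are called \emph{commensurable} if one is the image of the
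other under a homography with rational coefficients. Our first result applies to
convergents, and even to approximations whose exponent is slightly smaller than $2$.

\begin{theorem}\label{T1}
Let $\alpha_1,\dots,\alpha_k$ be real algebraic numbers of degree at least three,
not necessarily distinct. Let $P$ be a non-zero complex polynomial in $2k$ variables
and let $\eps>0$. There exists $\delta>0$ such that
\[
P(r_1,s_1,\dots,r_k,s_k)\ne0
\]
for all integers $r_i,s_i$ which satisfy
\begin{equation}\label{approx}
s_i\ge1/\delta,\qquad |\alpha_i-r_i/s_i|\le s_i^{-2+\delta}\qquad(1\le i\le k)
\end{equation}
and, whenever $i\ne i'$ and $\alpha_i,\alpha_{i'}$ are commensurable,
\begin{equation}\label{sep}
\max\{s_i,s_{i'}\}\ge\min\{s_i,s_{i'}\}^{1+\eps}.
\end{equation}
\end{theorem}

Pell's equation shows that quadratic numbers must be excluded. Some separation is
needed as well, since two consecutive convergents have determinant $\pm1$.

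Newton's method for $\sqrt2$ produces $3/2,17/12,577/408,\dots$, and all these
fractions are convergents. Theorem \ref{T1} implies that nothing similar exists for
$\sqrt[3]2$, whatever the order of the iteration and the number of auxiliary
variables.

\begin{theorem}\label{T2}
Let $\alpha$ be a real algebraic number of degree at least three. Let $Y$ be an
irreducible complex variety of dimension $d$, let $\varphi$ be a rational self-map
of $Y$ and let $f$ be a rational function on $Y$. Let $(y_j)_{j\ge0}$ be an orbit of
$\varphi$ along which $\varphi$ and $f$ are defined. Assume that $f(y_j)=r_j/s_j$
with integers $r_j$ and $s_j\ge2$, and that $s_{j+1}\ge s_j^{1+\eps}$ for some
$\eps>0$ and all $j$. Then there is $\delta>0$ such that, among any $d+1$ consecutive
large indices, at least one satisfies $|\alpha-r_j/s_j|>s_j^{-2+\delta}$.
\end{theorem}

We now turn to the partial quotients. Let $\alpha=[a_0;a_1,a_2,\dots]$ have
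convergents $p_n/q_n$. A \emph{block} of $\alpha$ is a word $U=a_{m+1}\dots a_n$,
with $0\le m<n$, together with its position. Its \emph{level} is $q_n$, its matrix is
\[
M(U)=\begin{pmatrix}a_{m+1}&1\\1&0\end{pmatrix}\cdots
\begin{pmatrix}a_n&1\\1&0\end{pmatrix},
\]
and its \emph{continuant} $K(U)$ is the upper left entry of $M(U)$. Two blocks are
\emph{disjoint} if they do not overlap or if they belong to different numbers. In
the next two statements, the blocks are taken from a fixed finite set of pairwise
non-commensurable real algebraic numbers of degree at least three.

\begin{theorem}\label{T3}
Let $\eps>0$. If $Q$ is sufficiently large, then any two disjoint blocks $U,U'$ of
level at most $Q$ satisfy
\[
\gcd\bigl(K(U),K(U')\bigr)\le Q^{\eps}.
\]
In particular, the convergents to a real algebraic number of degree at least three
satisfy $\gcd(q_m,q_n)\le q_n^\eps$ for every large $n$ and every $m<n$.
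\end{theorem}

A word $U$ and its mirror image have the same continuant, which is at least
$2^{(|U|-1)/2}$. Thus Theorem \ref{T3} contains both transcendence criteria of
\cite{Bu13}, and with them the theorem on automatic continued fractions. It is a
special case of the following criterion, where $G$ denotes the group of complex
$2\times2$ matrices of determinant $\pm1$.

\begin{theorem}\label{T4}
Let $P,P'$ be integer polynomials in the entries of $k$ matrices of size $2\times2$,
let $\ell$ be a prime and let $\eps>0$. Let $Q$ be sufficiently large, let
$U_1,\dots,U_k$ be pairwise disjoint blocks of level at most $Q$ with
$K(U_i)\ge Q^\eps$, and put $\mathbf M=(M(U_1),\dots,M(U_k))$.
\begin{itemize}
\item[(i)] If $P$ vanishes identically on no component of $G^k$, then
$P(\mathbf M)\ne0$, and the largest power of $\ell$ dividing $P(\mathbf M)$ is at
most $Q^\eps$.
\item[(ii)] If the common zeros of $P$ and $P'$ have codimension at least two in
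$G^k$, then $\gcd(P(\mathbf M),P'(\mathbf M))\le Q^\eps$.
\end{itemize}
\end{theorem}

For example, the matrices of two long disjoint blocks cannot have the same trace and
cannot commute, and one continuant cannot be the sum of two others.

Approximate relations are impossible too. Set
\[
\xi_n=[0;a_{n+1},a_{n+2},\dots],\qquad \eta_n=[0;a_n,a_{n-1},\dots,a_1].
\]

\begin{theorem}\label{T5}
Let $\alpha$ be a real algebraic number of degree at least three, let $P$ be a
non-zero polynomial in $2k$ variables with algebraic coefficients, and let $\eps>0$.
If $n_1$ is sufficiently large and $q_{n_{i+1}}\ge q_{n_i}^{1+\eps}$ for $1\le i<k$,
then
\[
|P(\xi_{n_1},\eta_{n_1},\dots,\xi_{n_k},\eta_{n_k})|\ge q_{n_k}^{-\eps}.
\]
\end{theorem}

The lower bound for $\xi_{n_1}$ is Roth's theorem. Those for $\xi_{n_1}-\xi_{n_2}$
and $\xi_{n_1}-\eta_{n_2}$ correspond to the two criteria of \cite{Bu13}. An analogue
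for integer bases is given in Section 6.

All these statements come from one general result, Theorem \ref{main}. The Subspace
Theorem describes the solutions of a system of linear inequalities whose exponents
have a negative sum. Theorem \ref{main} describes them when the sum is zero, which is
the case for convergents and also for $S$-units. The following consequence can be
stated without preparation. Throughout, $S$ is a finite set of places of $\Q$
containing $\infty$, each $|\cdot|_v$ is extended to $\Qb\subset\C$ (by the usual
modulus if $v=\infty$), and $|\x|$ is the maximum norm.

\begin{theorem}\label{T6}
Let $n\ge2$ and let $X\subset\C^n$ be an irreducible closed subvariety which is
defined over $\Q$ and spans $\C^n$. Assume that the stabilizer of $X$ in $\GL_n(\C)$
has finite image in $\PGL_n(\C)$. For $v\in S$, let $L_{v,1},\dots,L_{v,n}$ be
linearly independent linear forms with algebraic coefficients. Then there is
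$\delta>0$ such that the primitive points $\x\in X\cap\Z^n$ with
\[
\prod_{v\in S}\prod_{i=1}^n|L_{v,i}(\x)|_v\le|\x|^{\delta}
\]
are not Zariski dense in $X$.
\end{theorem}

The point is that the exponent is positive, whereas in the Subspace Theorem it has
to be negative.

We comment on the origin of the method. The use of all polynomials of bounded degree
on a variety in Diophantine approximation is developed by Faltings and W\"ustholz
\cite{FW}, Evertse and Ferretti \cite{EF}, Corvaja and Zannier \cite{CZ04}, and Ru and
Vojta \cite{RV}. They obtain degeneracy when a numerical invariant of the variety
satisfies a strict inequality. Our contribution is the treatment of the case of
equality. By the tensor product theorem of \cite{FW}, the weak inequality always
holds at the critical exponent. We show that equality forces the variety to have a
one-parameter group of symmetries, and we then use the fact that its group of
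symmetries is defined over $\Q$. The argument is guided by the Tannakian structure of
semistable filtered spaces, although no Tannakian theory is needed. The group
attached in this way to Roth's inequality for one algebraic number was determined by
Fujimori \cite{Fu}. The passage to greatest common divisors adapts the method of
Bugeaud, Corvaja and Zannier \cite{BCZ,CZ05} and of Levin \cite{Le} for $S$-units.

\section{Auxiliary results}

We begin with continued fractions. Put $p_{-1}=1$, $q_{-1}=0$ and
$M_n=\left(\begin{smallmatrix}p_n&p_{n-1}\\q_n&q_{n-1}\end{smallmatrix}\right)$ for
$n\ge0$, so that $\det M_n=(-1)^{n+1}$. For $U=a_{m+1}\dots a_n$ we have
\begin{equation}\label{cf1}
M_n=M_mM(U),\qquad q_n=q_mK(U)+q_{m-1}K(a_{m+2}\dots a_n),
\end{equation}
where the empty word has continuant $1$. Both columns $(p,q)$ of $M_n$ satisfy
\begin{equation}\label{cf2}
|q|\le q_n,\qquad|q\alpha-p|\le q_n^{-1}.
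\end{equation}
Moreover,
\begin{equation}\label{cf3}
\xi_n=-\frac{q_n\alpha-p_n}{q_{n-1}\alpha-p_{n-1}},\qquad
\eta_n=\frac{q_{n-1}}{q_n}.
\end{equation}

We need two deep results. For the first one, see \cite{Schl,Schm} or \cite{Bi}.

\begin{theorem}[Schmidt, Schlickewei]\label{ST}
Let $m\ge2$ and $\eps>0$. For $v\in S$, let $\Lambda_{v,1},\dots,\Lambda_{v,m}$ be
linearly independent linear forms in $m$ variables with algebraic coefficients.
Finitely many proper subspaces of $\Q^m$ contain all the non-zero $\z\in\Z^m$ with
$\prod_{v\in S}\prod_{i}|\Lambda_{v,i}(\z)|_v\le|\z|^{-\eps}$.
\end{theorem}

The second one concerns filtrations. Let $W$ be a finite-dimensional vector space
over $\Qb$. A basis $(e_i)$ and real numbers $t_i$ define a \emph{filtration}, that
is, a weight function
\[
w\Bigl(\sum\lambda_ie_i\Bigr)=\max\{t_i:\lambda_i\ne0\},\qquad w(0)=-\infty,
\]
which extends to $W\otimes\C$. Any basis in which $w$ has this form is called
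\emph{adapted}, and every non-zero vector belongs to an adapted basis. The
\emph{degree} $\sum t_i$ does not depend on the adapted basis. If $w'\le w$ are two
filtrations of $W$, then the degree of $w'$ is at most that of $w$, with equality
only if $w'=w$.

A subspace carries the restriction of $w$. In a quotient, the weight of a class is
the least weight of a representative. The weights of an adapted basis of $W$ are
those of the subspace together with those of the quotient, so the degree is additive.
Direct sums, tensor products and duals are filtered by respectively collecting,
adding and negating the weights of adapted bases. Thus $u\in\Hom(W,W')$ has weight
$\max_i\,(w(u(e_i))-w(e_i))$.

A \emph{splitting} of $w$ is an endomorphism $h$ of $W\otimes\C$ which is diagonal
in some adapted basis of $W\otimes\C$, with the weights as eigenvalues. Equivalently,
\begin{equation}\label{split}
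w\bigl(h(e)-w(e)e\bigr)<w(e)\qquad\text{for all }e\ne0.
\end{equation}
Hence the splittings are obtained from any one of them by adding the endomorphisms
of negative weight. If $h$ is a splitting for $W$, then $\ad h=[h,\cdot\,]$ is one
for $\End W$. If a subspace $W'$ is stable under a splitting $h$, then
\begin{equation}\label{trace}
\deg W'=\tr(h|W').
\end{equation}

A \emph{filtered space} is a finite-dimensional vector space $E$ over $\Q$ with a
filtration $w_v$ of $E\otimes\Qb$ for each $v\in S$. Its degree $\deg E$ is the sum
of the degrees of the $w_v$. We call $E$ \emph{critical} if $\deg E=0$ and
$\deg F\ge0$ for every $\Q$-subspace $F$ of $E$. Up to the sign of the weights, this
means that $E$ is semistable of slope zero.

\begin{theorem}[Faltings--W\"ustholz, Totaro]\label{FWT}
The tensor product of two critical spaces is critical.
\end{theorem}

\begin{proof}
See \cite[Theorem 4.1]{FW}, and also \cite{To,Co}. One reduces to filtrations
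defined over the ground field by extending scalars to a finite Galois extension and
adjoining all the conjugate filtrations. This preserves semistability, because the
maximal destabilizing subspace is unique and hence defined over $\Q$.
\end{proof}

The next lemma is standard.

\begin{lemma}\label{strict}
{\rm(a)} Duals and direct sums of critical spaces are critical. If $E$ is critical
and $F\subset E$ has degree $0$, then $F$ and $E/F$ are critical.

{\rm(b)} Let $\psi:E\to E'$ be a $\Q$-linear map between critical spaces which
increases no weight. Then its kernel and its image have degree $0$. For each $v$,
every element of $\psi(E\otimes\C)$ has a preimage of the same weight $w_v$.

{\rm(c)} The symmetric powers of a critical space are critical.
\end{lemma}

\begin{proof}
(a) For $F\subset E^*$ we have $\deg F=-\deg(E/F^\perp)=\deg F^\perp\ge0$. For
$F\subset E\oplus E'$ with projection $F'$ in $E'$, we have
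$\deg F\ge\deg(F\cap E)+\deg F'\ge0$. The last assertion follows from additivity.

(b) On $\psi(E)\simeq E/\ker\psi$, the filtrations induced from $E'$ are bounded
above by the quotient filtrations. Therefore
\[
0\le\deg\psi(E)\le\deg(E/\ker\psi)=-\deg\ker\psi\le0.
\]
Equality holds throughout, so the two filtrations coincide for each $v$.

(c) The $k$-th symmetric power is the image of the symmetrization map of
$E^{\otimes k}$. Apply Theorem \ref{FWT} and (b).
\end{proof}

Finally, a sequence $(\x_j)$ in $\Q^n$ is \emph{generic} in a Zariski closed set
$X\subset\C^n$ if it lies in $X$ and each proper closed subset of $X$ contains $\x_j$
for only finitely many $j$. Then $X$ is irreducible and, being the closure of a set
of rational points, its ideal is generated by rational polynomials. Every sequence
has a generic subsequence: take for $X$ a minimal closed set containing $\x_j$ for
infinitely many $j$.

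\section{The Subspace Theorem at the critical exponent}

For $v\in S$, let $L_{v,1},\dots,L_{v,n}$ be linearly independent linear forms in
$\x=(x_1,\dots,x_n)$ with algebraic coefficients, and let $c_{v,1},\dots,c_{v,n}$ be
real numbers. The space $E$ of rational linear forms in $\x$ is filtered by giving
$L_{v,i}$ the weight $c_{v,i}$ at $v$. We extend $w_v$ to polynomials as the weighted
degree in $L_{v,1},\dots,L_{v,n}$.

Let $\Z_S$ be the ring of $S$-integers. We consider real numbers $Q_j\to\infty$ and
points $\x_j\in\Z_S^n$ such that
\begin{equation}\label{system}
|L_{v,i}(\x_j)|_v\le Q_j^{c_{v,i}+o(1)}\qquad(v\in S,\ 1\le i\le n).
\end{equation}
We assume that $(\x_j)$ is generic in a variety $X$, with ideal $I\subset\Q[\x]$.

An endomorphism $D$ of $E\otimes\C$ acts on polynomials as a derivation. If it
preserves $I\otimes\C$, then the linear substitutions $\exp(tD)$ preserve $X$.

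\begin{theorem}\label{main}
Assume that $E$ is critical. This holds automatically if $\sum_{v,i}c_{v,i}\le0$ and
$X$ spans $\C^n$. Let $v\in S$.
\begin{itemize}
\item[(i)] Let $\h\subset\End E$ be a $\Q$-subspace of degree $0$ such that
$\h\otimes\C$ contains a splitting of $w_v$. Then $\g=\{D\in\h:DI\subset I\}$ has
degree $0$, and $\g\otimes\C$ contains a splitting of $w_v$.
\item[(ii)] Let $f\in\Qb[\x]$ be non-zero on $X$. Then $|f(\x_j)|_v=Q_j^{t+o(1)}$,
where $t$ is the least weight $w_v$ of a polynomial which coincides with $f$ on $X$.
\item[(iii)] Let $f,g\in\Z[\x]$ be such that their set of common zeros on $X$ is
empty or has codimension at least two. Then the part prime to $S$ of
$\gcd(f(\x_j),g(\x_j))$ is $Q_j^{o(1)}$.
\end{itemize}
\end{theorem}

With $\h=\End E$, assertion (i) says that $X$ is defined by weighted homogeneous
equations in suitable linear coordinates adapted to $w_v$. When the $L_{v,i}$ are
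the coordinates and the coordinates of the $\x_j$ are $S$-units, the three assertions
correspond, over $\Q$, to theorems of Laurent \cite{La}, Evertse \cite{Ev} and Levin
\cite{Le}, respectively.

Let $\mathcal P_N$ be the space of rational polynomials of degree at most $N$, and put
\[
I_N=I\cap\mathcal P_N,\qquad R=\Q[\x]/I,\qquad R_N=\mathcal P_N/I_N\subset R.
\]
We give $R_N$ the quotient filtrations. By \eqref{system}, every non-zero
$\phi\in R_N\otimes\Qb$ satisfies
\begin{equation}\label{upper}
|\phi(\x_j)|_v\le Q_j^{w_v(\phi)+o(1)}.
\end{equation}
The Subspace Theorem enters only through the following lemma, in which $E$ need not
be critical.

\begin{lemma}\label{lower}
Let $F\subset R$ be a $\Q$-subspace with basis $\phi_1,\dots,\phi_m$. Let $d_j$ be
positive integers prime to $S$ such that $\phi_i(\x_j)\in d_j\Z_S$ for all $i,j$. For
$v\in S$, let $\phi_{v,1},\dots,\phi_{v,m}$ be a basis of $F\otimes\Qb$. Then
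\begin{equation}\label{prod}
\prod_{v\in S}\prod_{i=1}^m|\phi_{v,i}(\x_j)|_v\ge d_j^{\,m}\,Q_j^{-o(1)}.
\end{equation}
In particular, if $F\subset R_N$, then
$\deg F\ge m\limsup_j(\log d_j/\log Q_j)$.
\end{lemma}

The choice $d_j=1$ is always possible, after clearing denominators in the $\phi_i$.

\begin{proof}
Let $\z_j=d_j^{-1}(\phi_1(\x_j),\dots,\phi_m(\x_j))\in\Z_S^m$. Since $(\x_j)$ is
generic, a proper subspace of $\Q^m$ contains $\z_j$ for only finitely many $j$.
Write $\phi_{v,i}=\Lambda_{v,i}(\phi_1,\dots,\phi_m)$ with linear forms
$\Lambda_{v,i}$. The left-hand side of \eqref{prod} equals
$d_j^{\,m}\prod_{v,i}|\Lambda_{v,i}(\z_j)|_v$, and this is unchanged when $\z_j$ is
multiplied by an $S$-unit. Choose the unit so as to get a point $\z'_j\in\Z^m$
divisible by no prime of $S$. Then
\[
|\z'_j|=\prod_{v\in S}\max_i|z_{j,i}|_v\le Q_j^{O(1)}.
\]
If $m=1$, then $\z'_j=\pm1$ and we are done. If $m\ge2$, Theorem \ref{ST} gives
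$\prod_{v,i}|\Lambda_{v,i}(\z'_j)|_v>|\z'_j|^{-\eps}$ for every $\eps>0$ and all large
$j$. This proves \eqref{prod}. For the last assertion, take adapted bases and use
\eqref{upper}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $X$ spans $\C^n$, then every subspace $F$ of $E$ embeds in $R$. Applying
\eqref{prod} and \eqref{system} to bases adapted to the filtrations induced from $E$,
we get $\deg F\ge0$. If moreover $\deg E=\sum c_{v,i}\le0$, then $E$ is critical.

From now on $E$ is critical. By Lemma \ref{strict}, so is $\mathcal P_N$. Hence
$\deg R_N=-\deg I_N\le0$. On the other hand, Lemma \ref{lower} gives $\deg R_N\ge0$.
We conclude that
\begin{equation}\label{key}
I_N\text{ and }R_N\text{ are critical for every }N.
\end{equation}

(i) Choose $N$ such that $I_N$ generates $I$, and consider the map
\[
\psi:\h\longrightarrow\Hom(I_N,R_N),\qquad\psi(D)(f)=Df\bmod I_N .
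\]
Its kernel is $\g$. By Theorem \ref{FWT}, Lemma \ref{strict}(a) and \eqref{key}, its
source and its target are critical. A derivation of weight $t$ raises weighted
degrees by at most $t$, so $\psi$ increases no weight. By Lemma \ref{strict}(b), we
have $\deg\g=0$.

Let $h_0\in\h\otimes\C$ be a splitting of $w_v$ on $E$. As a derivation, it is a
splitting of $w_v$ on $\mathcal P_N$. If $f\in I_N\otimes\C$ has weight $t$, then
$\psi(h_0)(f)$ is also the class of $h_0f-tf$, whose weight is less than $t$ by
\eqref{split}. Thus $\psi(h_0)$ has negative weight. By Lemma \ref{strict}(b), there
is $D\in\h\otimes\C$ of negative weight with $\psi(D)=\psi(h_0)$. Then $h_0-D$ is a
splitting of $w_v$ which lies in $\g\otimes\C$.

(ii) Let $N$ be at least the degree of $f$, and let $t_N$ be the weight at $v$ of
the class of $f$ in $R_N\otimes\Qb$. Choose an adapted basis of $R_N\otimes\Qb$ at
each place of $S$, the one at $v$ containing the class of $f$. The weights of all the
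elements of these bases add up to $\deg R_N=0$. Each element satisfies \eqref{upper},
while the product of their absolute values is at least $Q_j^{-o(1)}$ by \eqref{prod}.
Hence $|f(\x_j)|_v=Q_j^{t_N+o(1)}$. It follows that $t_N$ does not depend on $N$, so
that $t_N=t$.

(iii) Let $d_j$ be the integer to be estimated, let $r=\dim X$, and let $J$ be the
ideal of $R$ generated by $f$ and $g$. Put $F=R_N\cap J$. With implied constants
independent of $N$, the Hilbert functions of $R$ and $R/J$ satisfy
\[
\dim R_N\gg N^r,\qquad\dim(R_N/F)\ll N^{r-2}.
\]
The weights of $R_N/F$ occur among those of $\mathcal P_N$, so they are $O(N)$. By
\eqref{key},
\[
\deg F=-\deg(R_N/F)\ll N^{r-1}.
\]
The space $F$ has a basis consisting of classes of polynomials $af+bg$ with
$a,b\in\Z[\x]$, and their values at $\x_j$ lie in $d_j\Z_S$. For large $N$, Lemma
\ref{lower} gives
\[
\limsup_{j\to\infty}\frac{\log d_j}{\log Q_j}\le\frac{\deg F}{\dim F}\ll\frac1N .
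\]
We conclude by letting $N$ tend to infinity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T6}]
Assume that the solutions are dense for every $\delta>0$. Enumerate the rational
polynomials which are non-zero on $X$, and let $\x_j$ be a solution for $\delta=1/j$
at which none of the first $j$ of them vanishes. This sequence is generic in $X$.
Since $X$ is not a point, $Q_j=|\x_j|$ tends to infinity.

For large $j$ we have $L_{v,i}(\x_j)\ne0$, and Liouville's inequality shows that
$\log|L_{v,i}(\x_j)|_v/\log Q_j$ is bounded. Along a subsequence it tends to a limit
$c_{v,i}$, and $\sum c_{v,i}\le0$. By Theorem \ref{main}(i), each $w_v$ has a
splitting $h_v$ such that $\exp(th_v)$ preserves $X$ for all $t$. Our hypothesis on
the stabilizer forces $h_v$ to be scalar, that is, $c_{v,1}=\dots=c_{v,n}$. But
$\max_ic_{v,i}$ equals $1$ for $v=\infty$ and, the points being primitive, it equals
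$0$ at the other places. Thus $\sum c_{v,i}=n$, a contradiction.
\end{proof}

\section{Symmetries of the relations between rational approximations}

For approximations to numbers of degree at least three, the single symmetry provided
by Theorem \ref{main} forces the presence of many others.

\begin{theorem}\label{sl2}
Let $\alpha_1,\dots,\alpha_k$ be real algebraic numbers of degree at least three and
let $c_1,\dots,c_k\ge0$. Assume that $\alpha_i$ and $\alpha_{i'}$ are not commensurable
whenever $i\ne i'$ and $c_i=c_{i'}>0$. Let $Q_j\to\infty$ and let
$\x_j=(A_{1,j},\dots,A_{k,j})$, where $A_{i,j}$ is an integer matrix of size
$2\times m_i$ all of whose columns $(p,q)$ satisfy
\[
|q|\le Q_j^{c_i+o(1)},\qquad|q\alpha_i-p|\le Q_j^{-c_i+o(1)}.
\]
Assume that $(\x_j)$ is generic in $X$. Then, for every $i$ with $c_i>0$, the variety
$X$ is stable under left multiplication of the $i$-th matrix by $\SL_2(\C)$.
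Moreover, Theorem \ref{main} applies to this system for any $S$, with all weights
equal to $0$ at the primes of $S$.
\end{theorem}

\begin{proof}
The space $E$ is a direct sum of planes, one for each column. In a plane belonging to
the $i$-th matrix, the forms $q$ and $q\alpha_i-p$ have weights $c_i$ and $-c_i$. Since
$\alpha_i$ is irrational, every rational line has degree $c_i\ge0$. Hence these planes
are critical, and so is $E$.

In the rest of the proof we only use the indices $i$ with $c_i>0$. Let
$\s_i\simeq\mathfrak{sl}_2(\Q)$ be the Lie algebra of traceless endomorphisms of
$\Q p+\Q q$, acting in the same way on all the columns of the $i$-th matrix and by
zero on the other columns. Put $\h=\bigoplus\s_i$. Clearly $\h\otimes\C$ contains a
splitting $h_0$ of $w_\infty$. The map $\ad h_0$ preserves each $\s_i\otimes\C$ and
has trace zero on it. By \eqref{trace}, the spaces $\s_i$ and $\h$ have degree $0$, so
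they are critical. The projections $\h\to\s_i$ commute with $\ad h_0$, so they
increase no weight.

By Theorem \ref{main}(i), the rational Lie algebra $\g=\{D\in\h:DI\subset I\}$ is
critical, and $\g\otimes\C$ contains a splitting $h=(h_i)$ of $w_\infty$. The
eigenvalues of $h_i$ are $\pm c_i$, and $q\alpha_i-p$ spans the eigenline for $-c_i$.
It suffices to prove that $\g=\h$.

\smallskip
$\bullet$ First step: the image $\g_i$ of $\g$ in $\s_i$ is equal to $\s_i$.

By Lemma \ref{strict}(b), we have $\deg\g_i=0$. The Lie algebra $\g_i\otimes\C$
contains $h_i$, hence is stable under $\ad h_i$, and the trace of $\ad h_i$ on it is
zero by \eqref{trace}. The eigenvalues of $\ad h_i$ on $\s_i\otimes\C$ are
$-2c_i,0,2c_i$. Thus either $\g_i=\s_i$ or $\g_i\otimes\C=\C h_i$. In the latter case
$q\alpha_i-p$ is an eigenvector of a non-zero traceless rational matrix. Then
$\alpha_i$ has degree at most two, which is excluded.

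\smallskip
$\bullet$ Second step: for $i\ne i'$, the algebra $\g$ maps onto $\s_i\oplus\s_{i'}$.

Otherwise, by the first step and Goursat's lemma, its image is the graph of an
isomorphism $\s_i\to\s_{i'}$. Every automorphism of $\mathfrak{sl}_2(\Q)$ is the
conjugation by some $\gamma\in\GL_2(\Q)$, so $h_{i'}=\gamma h_i\gamma^{-1}$. Comparing
eigenvalues and eigenlines, we find that $c_i=c_{i'}$ and that $\gamma$ sends
$q\alpha_i-p$ to a multiple of $q\alpha_{i'}-p$. Then $\alpha_i$ and $\alpha_{i'}$ are
commensurable, contrary to our assumption.

\smallskip
We finish with a well-known argument of Ribet \cite{Ri}. Fix $i$. For each $i'\ne i$,
the kernel of $\g\to\s_{i'}$ is an ideal of $\g$ which maps onto $\s_i$. The iterated
bracket of these ideals is contained in $\s_i$, and it still maps onto $\s_i$ because
$[\s_i,\s_i]=\s_i$. Hence $\s_i\subset\g$ for every $i$.
\end{proof}

\section{Proofs of Theorems \ref{T1} to \ref{T5}}

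We omit the index $j$ of a sequence when no confusion can arise.

\begin{proof}[Proof of Theorem \ref{T1}]
It is enough to show that any sequence of tuples $(r_1,s_1,\dots,r_k,s_k)$ satisfying
\eqref{sep}, and satisfying \eqref{approx} with $\delta=\delta_j\to0$, is Zariski
dense in $\C^{2k}$. We use induction on $k$, the case $k=0$ being trivial.

Put $Q=\max_is_i$. Pass to a subsequence which is generic in a variety $X$ and along
which the limits $c_i=\lim\log s_i/\log Q$ exist. At least one $c_i$ equals $1$. If
$i\ne i'$ and $c_i=c_{i'}>0$, then the inequality \eqref{sep} fails for large $j$, so
$\alpha_i$ and $\alpha_{i'}$ are not commensurable. Thus Theorem \ref{sl2} applies,
with all $m_i$ equal to $1$.

The orbit of a non-zero vector under $\SL_2(\C)$ is dense in $\C^2$. Therefore a term
of the sequence stays in $X$ when its pairs $(r_i,s_i)$ with $c_i>0$ are replaced by
arbitrary vectors. The tuples formed by the remaining pairs are Zariski dense, by the
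induction hypothesis. Hence $X=\C^{2k}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
The map $y\mapsto(f(y),f(\varphi(y)),\dots,f(\varphi^d(y)))$ is defined on an open
subset of $Y$ containing the orbit. Since $\dim Y=d$, its image lies in a
hypersurface of $\C^{d+1}$. Clearing denominators, we get a non-zero polynomial which
vanishes at $(r_j,s_j,\dots,r_{j+d},s_{j+d})$ for every $j$. Now apply Theorem
\ref{T1} with $k=d+1$ and all $\alpha_i$ equal to $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Consider a sequence of counterexamples to one of the assertions, with $Q\to\infty$.
Let $U_i$ occupy the positions $m_i+1,\dots,n_i$. After extracting a subsequence, we
may assume that $U_i$ is a block of a fixed number $\beta_i$, that the parities of
$m_i$ and $n_i$ are fixed, and that the limits
\[
b_i=\lim\frac{\log q_{m_i}}{\log Q},\qquad c_i=\lim\frac{\log q_{n_i}}{\log Q}
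\]
exist, the convergents being those of $\beta_i$. We may also assume that the points
$\x=(M_{m_i},M_{n_i})_{1\le i\le k}$ form a generic sequence in a variety $X$. Number
the blocks so that $c_1\le\dots\le c_k$.

By \eqref{cf1}, we have $c_i\ge b_i+\eps$. If $U_i$ precedes $U_{i'}$ in the expansion
of the same number, then $c_{i'}\ge b_{i'}+\eps\ge c_i+\eps$. Hence the $k$ pairs
$(\beta_i,c_i)$ are distinct. Give $M_{m_i}$ the label $(\beta_i,b_i)$ and $M_{n_i}$
the label $(\beta_i,c_i)$, and juxtapose the matrices with the same label. By
\eqref{cf2} and Theorem \ref{sl2}, the variety $X$ is stable under $H=\SL_2(\C)^k$,
where the $i$-th factor multiplies on the left all the matrices labelled
$(\beta_i,c_i)$.

The determinants of our $2k$ matrices are constant on $X$ and equal to $\pm1$. So
\[
B:(A_i,A'_i)_{1\le i\le k}\longmapsto(A_i^{-1}A'_i)_{1\le i\le k}
\]
is given on $X$ by integer polynomials, and it maps $X$ to a component $G_0$ of $G^k$.
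By \eqref{cf1}, we have $B(\x)=\mathbf M$. For $x=(A_i,A'_i)_i\in X$ and
$g=(g_i)\in H$, the $i$-th component of $B(gx)$ is either $A_i^{-1}g_iA'_i$ or
$A_i^{-1}g_{i'}^{-1}g_iA'_i$. In the second case $c_{i'}=b_i<c_i$, so that $i'<i$.
Solving successively for $g_1,\dots,g_k$, we see that $g\mapsto B(gx)$ is an
isomorphism from $H$ onto $G_0$.

Let $Z$ be a non-empty closed subset of $G_0$. The set
$\{(g,x)\in H\times X:B(gx)\in Z\}$ is isomorphic to $H\times B^{-1}(Z)$, and its
fibres over $X$ are isomorphic to $Z$. Comparing dimensions, we find that the
codimension of $B^{-1}(Z)$ in $X$ equals that of $Z$ in $G_0$.

In case (i), the polynomial $P\circ B$ is therefore non-zero on $X$, and
$P(\mathbf M)\ne0$ for large $j$. Theorem \ref{main}(ii), with $S=\{\infty,\ell\}$ and
$v=\ell$, gives $|P(\mathbf M)|_\ell=Q^{o(1)}$. In case (ii), Theorem
\ref{main}(iii), with $S=\{\infty\}$, gives
$\gcd(P(\mathbf M),P'(\mathbf M))=Q^{o(1)}$. In both cases we reach a contradiction.
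\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
The bound is trivial if one of the continuants is less than $Q^\eps$. Otherwise apply
Theorem \ref{T4}(ii) with $k=2$, taking for $P$ and $P'$ the upper left entries of the
two matrices. For the last assertion we may assume that $1\le m\le n-2$. Then
\eqref{cf1} shows that $\gcd(q_m,q_n)$ is the greatest common divisor of
$K(a_1\dots a_m)$ and $K(a_{m+2}\dots a_n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T5}]
Consider a sequence of counterexamples with $n_1\to\infty$, and put $Q=q_{n_k}$. We
may assume that the parities of the $n_i$ are fixed, that the limits
$c_i=\lim\log q_{n_i}/\log Q$ exist, and that the points
$\x=(M_{n_1},\dots,M_{n_k})$ form a generic sequence in a variety $X$. The positive
$c_i$ are distinct. The orbit of an invertible matrix under $\SL_2(\C)$ consists of
all the matrices with the same determinant. So the induction used for Theorem
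\ref{T1} shows that $X$ is a whole component of $G^k$.

On the $i$-th matrix
$\left(\begin{smallmatrix}p&p'\\q&q'\end{smallmatrix}\right)$ we use the coordinates
$u_i=q$ and $u'_i=q'$, of weight $c_i$, and $e_i=q\alpha-p$ and $e'_i=q'\alpha-p'$, of
weight $-c_i$. Then $X$ is defined by equations $e'_iu_i-e_iu'_i=\pm1$, so its ideal
is weighted homogeneous. With $d=\deg P$, the expression
\[
f=P\Bigl(-\frac{e_1}{e'_1},\frac{u'_1}{u_1},\dots,
-\frac{e_k}{e'_k},\frac{u'_k}{u_k}\Bigr)\prod_{i=1}^k(e'_iu_i)^d
\]
is a polynomial, homogeneous of weight $0$. It is non-zero on $X$, because the $2k$
ratios define a dominant rational map from $X$ to $\C^{2k}$. If a polynomial coincides
with $f$ on $X$, then so does its component of weight $0$, which is therefore
non-zero. Thus $t=0$ in Theorem \ref{main}(ii), and $|f(\x)|=Q^{o(1)}$.

By \eqref{cf2}, we have $|e'_iu_i|\le1$ at $\x$. Using \eqref{cf3}, we obtain
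\[
|P(\xi_{n_1},\eta_{n_1},\dots,\xi_{n_k},\eta_{n_k})|\ge|f(\x)|=Q^{o(1)},
\]
a contradiction.
\end{proof}

\section{Expansions in an integer base}

Theorem \ref{main} also applies to digits, with a solvable group in place of $\SL_2$.
We write $\lfloor\cdot\rfloor$ and $\{\cdot\}$ for the integer and fractional parts.
For the difference of two variables, the lower bound below corresponds to the
transcendence criterion of Adamczewski, Bugeaud and Luca \cite{ABL}.

\begin{theorem}
Let $b\ge2$ be an integer and let $\alpha$ be a real algebraic irrational number. Let
$P$ be a non-zero polynomial in $k$ variables with algebraic coefficients and let
$\eps>0$. If $n_1$ is sufficiently large and $n_{i+1}\ge(1+\eps)n_i$ for $1\le i<k$,
then
\[
P(\lfloor b^{n_1}\alpha\rfloor,\dots,\lfloor b^{n_k}\alpha\rfloor)\ne0
\quad\text{and}\quad
|P(\{b^{n_1}\alpha\},\dots,\{b^{n_k}\alpha\})|\ge b^{-\eps n_k}.
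\]
\end{theorem}

\begin{proof}
Consider a sequence of such tuples with $n_1\to\infty$. Put $s_i=b^{n_i}$,
$r_i=\lfloor s_i\alpha\rfloor$ and $Q=s_k$. We may assume that the points
$(r_i,s_i)_{i}$ form a generic sequence in a variety $X$ and that the limits
$c_i=\lim n_i/n_k$ exist. The positive $c_i$ are distinct.

Let $S$ consist of $\infty$ and the primes $\ell$ dividing $b$. Write
$|b|_\ell=b^{-\lambda_\ell}$, so that $\sum\lambda_\ell=1$. At $\infty$, give the forms
$s_i$ and $s_i\alpha-r_i$ the weights $c_i$ and $0$. At $\ell$, give $s_i$ and $r_i$ the
weights $-\lambda_\ell c_i$ and $0$. Then \eqref{system} holds. The plane
$\Q r_i+\Q s_i$ and its line $\Q s_i$ have degree $0$, and its other rational lines
have degree $c_i$. Hence $E$ is critical.

Let $\h$ be spanned by the derivations $T_i=s_i\,\partial/\partial s_i$ and
$D_i=s_i\,\partial/\partial r_i$ with $c_i>0$. We have $[T_i,D_i]=D_i$. The elements
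$h=\sum c_i(T_i+\alpha D_i)$ and $-\lambda_\ell\sum c_iT_i$ are splittings of
$w_\infty$ and $w_\ell$. By \eqref{trace}, we get
$\deg\h=(1-\sum\lambda_\ell)\sum c_i=0$. Since $\ad h$ has no negative eigenvalue on
$\h\otimes\C$, the only splitting of $w_\infty$ in $\h\otimes\C$ is $h$. Theorem
\ref{main}(i) thus gives $h\in\g\otimes\C$.

Let $\tau$ be an automorphism of $\C$ with $\tau(\alpha)\ne\alpha$. As $\g$ is a Lie
algebra over $\Q$, the space $\g\otimes\C$ contains $\tau(h)$ and
\[
[h,\tau(h)]=(\tau(\alpha)-\alpha)\sum c_i\,\tau(c_i)\,D_i .
\]
The $D_i$ are eigenvectors of $\ad h$ with distinct eigenvalues $c_i$, so each of them
lies in $\g$. This means that $X$ is stable under $r_i\mapsto r_i+ts_i$, $t\in\C$,
whenever $c_i>0$.

Since $s_i\ne0$, the induction used for Theorem \ref{T1} shows that both
$(r_i)_i$ and $(s_i\alpha-r_i)_i$ map $X$ onto a dense subset of $\C^k$. The first
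assertion follows. The polynomial $f=P(s_1\alpha-r_1,\dots,s_k\alpha-r_k)$ is non-zero
on $X$ and has weight $0$ at $\infty$, where no non-zero polynomial has negative
weight. The second assertion now follows from Theorem \ref{main}(ii).
\end{proof}

\section{Concluding remarks}

We have not proved that the partial quotients of an algebraic number $\alpha$ of
degree at least three are unbounded. That question is, however, of the same nature as
Theorem \ref{T1}: \emph{the partial quotients of $\alpha$ are unbounded if, and only
if, the triples $(q_{n-1},q_n,q_{n+1})$ are Zariski dense in $\C^3$.} Indeed, if they
are bounded, the triples lie on finitely many planes $z=ay+x$. If they are not, take
a sequence of indices along which $a_{n+1}\to\infty$. By Roth's theorem, Theorem
\ref{sl2} applies to the $2\times3$ matrices formed by three consecutive convergents.
It shows that the closure of the triples contains infinitely many of these planes.

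Our results concern blocks which make up a fixed proportion of a prefix. They do not
improve the lower bound for the complexity given in \cite{St26}, and they do not cover
expansions such as $[0;1,2,1,1,2,1,1,1,2,\dots]$, which are generated by morphisms of
polynomial growth. Since the proofs use the Subspace Theorem, the thresholds in all
our statements are ineffective.

\end{document}
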